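\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mf}{\mathfrak}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cont}{cont}

\begin{document}

\title{Prime values of norm forms of density below $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of incomplete norm forms of degree $n$ in $47n/72$ variables is shown to represent infinitely many primes, in fact at least $96\%$ of the predicted number. These forms are thinner than $x^3+2y^3$. An asymptotic formula is proved for the prime values of a binary cubic form over an arbitrary number field.
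\end{abstract}

\maketitle

\section{Introduction}

The values of a form of degree $n$ in $m<n$ variables make up a thin sequence. The integer points in a box of side $X$ produce $O(X^m)$ numbers of size $O(X^n)$, and we call $m/n$ the (logarithmic) density. One can test how these numbers factor by averaging divisor functions, as Blomer \cite{Bl} did for $\tau_n$ and incomplete norm forms with $m=n-1$. A more severe test is the search for primes, and there the density $2/3$ marks a threshold.

Indeed, a sequence of $x^{1-\theta}$ integers of size $x$ cannot be equidistributed to moduli beyond $x^{1-\theta}$, and bilinear sums with arbitrary coefficients can only cancel if both variables exceed $x^{\theta}$. For $\theta>1/3$, neither kind of information sees products of three factors of equal size. Moreover, the usual dispersion argument requires one variable to lie between $x^{\theta}$ and $x^{1-2\theta}$, and this range is then empty. In this paper we find primes among the values of norm forms beyond this threshold.

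Our forms are the following. Let $F$ be any number field, of degree $d$, and let $K/F$ be any cubic extension, so that $K$ has degree $n=3d$. Let $\omega_1,\ldots,\omega_m\in K$ be linearly independent over $\Q$ and contained in a two-dimensional $F$-subspace of $K$. We write $m=2d-r$. If $\mf m$ is the fractional ideal generated by the $\omega_i$, then
$$f(\mathbf x):=\frac{N_{K/\Q}(x_1\omega_1+\ldots+x_m\omega_m)}{N\mf m}\in\Z[x_1,\ldots,x_m].$$
We assume that $f$ has no fixed prime divisor, and put
\begin{equation}\label{sing}
\varrho(q):=\frac{|\{\mathbf x\in(\Z/q\Z)^m: q\mid f(\mathbf x)\}|}{q^{m-1}},\qquad
\mf S:=\prod_p\Bigl(1-\frac{\varrho(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\end{equation}
The product converges to a positive number, see Section \ref{linear}. Let $\mathcal R\subseteq\R^m$ be a compact region of positive volume with piecewise smooth boundary on which $f$ does not vanish. Let $\pi_f(X\mathcal R)$ be the number of $\mathbf x\in X\mathcal R\cap\Z^m$ for which $|f(\mathbf x)|$ is prime.

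\begin{theorem}\label{thm1}
Suppose that $m\geq \frac{47}{72}n$, or equivalently $r\leq d/24$. Then
$$\pi_f(X\mathcal R)\geq\Bigl(1-19\frac{r^2}{d^2}+o(1)\Bigr)\frac{\mf S\,{\rm vol}(\mathcal R)X^m}{\log X^n}$$
as $X\to\infty$. If $r=0$, this holds with equality.
\end{theorem}

The constant $1-19r^2/d^2$ exceeds $0.96$, and the Bateman--Horn heuristic predicts the constant $1$. For instance, with $K=\Q(2^{1/72})$ and $F=\Q(2^{1/24})$ we see that
$$N_{K/\Q}\Bigl(\sum_{\substack{0\leq j\leq 69\\ j\not\equiv 2\,({\rm mod}\,3)}}x_j\,2^{j/72}\Bigr),$$
a form of degree $72$ in $47$ variables, represents infinitely many primes. So does $N_{F/\Q}(s^3+2t^3)$ with $s,t\in\cO_F$ and $\Tr_{F/\Q}t=0$, whenever $d\geq24$ and $2$ is not a cube in $F$.

An irreducible binary cubic form over $\cO_F$ can be written as $G(s,t)=g_0N_{K/F}(s-\vartheta t)$. If its coefficients are coprime and the $\omega_i$ are a basis of $\cO_F+\cO_F\vartheta$, then $f=\pm N_{F/\Q}G$ by Gauss' lemma. The case $r=0$ therefore contains the following result.

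\begin{theorem}\label{thm2}
Let $F$ be a number field and $G\in\cO_F[s,t]$ a cubic form, irreducible over $F$, such that no prime ideal divides all its values. Then $|N_{F/\Q}G(s,t)|$ is prime for infinitely many $s,t\in\cO_F$, with the asymptotic frequency given in Theorem \ref{thm1}.
\end{theorem}

The first thin polynomial shown to capture its primes was $x^2+y^4$, of density $3/4$, by Friedlander and Iwaniec \cite{FI}. Heath-Brown \cite{HB} reached density $2/3$ with $x^3+2y^3$, and Theorem \ref{thm2} for $F=\Q$ is due to Heath-Brown and Moroz \cite{HBM}. For norm forms made from the first $m$ elements of a power basis, Maynard \cite{Ma} obtained an asymptotic formula when $m/n\geq3/4$, and for pure fields a lower bound when $m/n\geq15/22$. Li \cite{Li} found primes $x^3+2y^3$ with $y\asymp x^{1-\gamma}$ for $\gamma<5/67$. His sequences reach every density above $43/67$, which is less than $47/72$, but they arise by shortening a variable in Heath-Brown's form and do not give a thinner polynomial. To my knowledge, no polynomial of density less than $2/3$ was known to represent infinitely many primes, apart from artificial constructions such as those encoding short intervals.

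Here is an outline of the proof, in which we ignore class groups. After scaling, the $\omega_i$ lie in the plane $\Tr_{K/F}v=0$. We detect the $r$ further linear conditions by additive characters $e_\xi$. We must then save $X^r$ in sums of $\alpha_a\beta_be_\xi(ab)$ over the solutions of $\Tr_{K/F}(ab)=0$. As in \cite{HB}, Cauchy's inequality produces two vectors $b_1,b_2$ orthogonal to $a$, so that $a=(b_1\times b_2)/D$, and $b_1,b_2$ lie in a common lattice depending on $D$. The phase is now a cubic polynomial in $b_1,b_2$ with large coefficients.

The new idea is to move $b_1$ and $b_2$ independently along \emph{the same} short vector $u$ of this lattice. Since $u\times u=0$, the cubic terms disappear, and the two shifts interact only through a bilinear phase. Its frequency is a value of the linear form $\xi$, and an average over all lattices shows that it is rarely close to a fraction with small denominator. This saves $X^{d/24}$ for generic $\xi$. The major arcs are treated by Heath-Brown's large sieve argument, carried out over $F$.

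For $r>0$ we do not obtain an asymptotic formula. The only terms we cannot evaluate are products of three primes of nearly equal size. They have a favourable sign and are discarded, as in Harman's sieve \cite{Ha} and in \cite{Li}.\\

\textbf{Notation:} We write $x=X^n$, $\cL=\log X$, $\cO=\cO_F$, $F_\R=F\otimes\R$ and $K_\R=K\otimes\R$. The absolute norms of ideals of $K$ and $F$ are $N$ and $N_F$. The relation $a\perp b$ means $\Tr_{K/F}(ab)=0$. The letter $\sigma$ runs over the $d$ embeddings of $F$ into $\mathbb C$. For $b\in K_\R$ let $|b|_\sigma$ be the largest modulus of the three conjugates of $b$ above $\sigma$, and $|b|=\max_\sigma|b|_\sigma$. For $\gamma\in F_\R$ let $\|\gamma\|$ be the distance from $\gamma$ to the inverse different $\cO^\vee$.

Implied constants may depend on $F$, $K$, the $\omega_i$ and, unless stated otherwise, on everything that is called fixed. This includes the small number $\varepsilon>0$, which may change from line to line, and the large numbers $C,C_1,\ldots$. The constants are ineffective.

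\section{Arithmetic in number fields}

We use two standard facts freely. First, a fractional ideal $\mf g$ of $F$ has
\begin{equation}\label{box}
\ll (N_F\mf g)^{-1}\prod_\sigma c_\sigma
\end{equation}
non-zero elements in a box $|t|_\sigma\leq c_\sigma$. Secondly, a non-zero element of a fixed fractional ideal has $O(\cL^n)$ associates of size $X^{O(1)}$.

\begin{lemma}\label{lattice}
Let $\Lambda$ be a finitely generated torsion-free $\cO$-module of rank $k\leq4$. Let $\Lambda\otimes\R$ carry a norm with $\|tv\|\leq|t|\,\|v\|$ for $t\in F_\R$. Let $\lambda_i$ be the least radius of a ball about $0$ containing $i$ vectors of $\Lambda$ that are independent over $F$. Then
$$|\{v\in\Lambda:\|v\|\leq R\}|\asymp\prod_{i=1}^k\Bigl(1+\frac R{\lambda_i}\Bigr)^d,\qquad
(\lambda_1\cdots\lambda_k)^d\asymp\frac{{\rm covol}(\Lambda)}{{\rm vol}\{\|v\|\leq1\}},$$
with constants depending only on $F$.
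\end{lemma}

\textbf{Proof.} Multiplication by an integral basis of $\cO$ shows that the successive minima of $\Lambda$ over $\Z$ are, up to constants, the $\lambda_i$ repeated $d$ times each. Both claims are then classical consequences of Minkowski's theory.

\begin{lemma}\label{div}
Let $\nu(v)$ be the number of factorizations $v=ab$ with $a,b$ in fixed fractional ideals of $K$ and $|a|,|b|\ll X$. Let $\Lambda\subseteq K$ be a fixed free $\Z$-module of rank $j$, let $1\leq Z\ll X$, and let $0\leq\phi\ll1$. With sums over $0\neq v\in\Lambda$, $|v|\leq Z$, we have
$$Z^{-j}\sum_v\nu(v)\phi(v)\ll\cL^{O(1)}\Bigl(Z^{-j}\sum_v\phi(v)\Bigr)^{1-\varepsilon}.$$
\end{lemma}

\textbf{Proof.} By scaling we may assume that everything is integral. Then $\nu(v)\ll\cL^n\tau((v))$, where $\tau$ counts ideal divisors. By H\"older's inequality it suffices to show $\sum_v\tau((v))^k\ll Z^j\cL^{O(1)}$ for each fixed $k$.

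By van der Corput's lemma (see \cite[Section 4]{HB}), $(v)$ has a divisor $\mf g$ with $N\mf g\leq N((v))^{1/n}\leq Z$ and $\tau((v))\ll\tau(\mf g)^{O(1)}$. Let $q\leq Z$ be the least positive integer in $\mf g$. The lattice $\Lambda\cap\mf g$ contains $q\Lambda$. Its index $i$ in $\Lambda$ is $\gg q$, because $iN_{K/\Q}v_0\in\mf g$ for a fixed $0\neq v_0\in\Lambda$. Hence $O(Z^j/q)$ of our $v$ lie in $\mf g$, and the sum is $\ll Z^j\sum_{q\leq Z}\tau(q)^{O(1)}/q$, as required.\\

Let $\Gamma$ be a fixed fractional ideal of $K$. The \emph{content} of $0\neq u\in\Gamma$ is the ideal of $\cO$ defined by $Fu\cap\Gamma=\cont(u)^{-1}u$. We call $u$ \emph{primitive} if $\cont(u)=\cO$. This is the case if $u\Gamma^{-1}$ has squarefree norm.

\begin{lemma}\label{height}
Let $H(u)=\prod_\sigma|u|_\sigma/N_F\cont(u)$. For $1\ll U\ll X$ we have
$$\sum_{0\neq u\in\Gamma,\ |u|\leq U}H(u)^{-2}\ll U^d\cL.$$
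\end{lemma}

\textbf{Proof.} Up to constants, $H$ is the height on the projective plane $K^\times/F^\times$. There are $O(T^3)$ points of height $\asymp T$ by \cite{Sch}. By \eqref{box}, each has $O(U^d/T)$ representatives in the sum. A dyadic summation completes the proof.\\

Define the \emph{size} of a unitary Hecke character of $K$ as the norm of its modulus plus the absolute values of its archimedean parameters. We quote the Siegel--Walfisz theorem for such characters from \cite{Mi}. It also follows from \cite[Lemma 4.5]{Ma} and Siegel's theorem.

\begin{lemma}\label{hecke}
If $\chi$ has size at most $(\log y)^C$ and is not of the form $\mf n\mapsto(N\mf n)^{it}$, then $\sum_{N\mf p\leq y}\chi(\mf p)\ll y\exp(-c\sqrt{\log y})$ for some $c=c(C,K)>0$.
\end{lemma}

\section{Linear sums}\label{linear}

We identify $\Z^m$ with $\cM=\sum_i\Z\omega_i$. Fix a smooth function $w\geq0$ on $\R^m$ with compact support on which $f\neq0$. By Euler's identity $\nabla f\neq0$ there. Hence the image of the measure $w(\mathbf t)\,{\rm d}\mathbf t$ under $|f|$ has a smooth density $g$ with compact support in $(0,\infty)$. We compare the two sequences
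$$\cA(\mf n):=\sum_{v\in\cM,\ (v)=\mf n\mf m}w(v/X),\qquad \cB(\mf n):=\mf SX^{m-n}g(N\mf n/x),$$
indexed by integral ideals of $K$, and we write $\cA[\phi]=\sum_{\mf n}\cA(\mf n)\phi(\mf n)$, similarly for $\cB$.

Let $\cM_{\mf a}=\cM\cap\mf a\mf m$. If $N\mf a$ is squarefree, then $\cM$ maps onto $\mf m/\mf a\mf m\cong\Z/N\mf a\Z$, so $\cM_{\mf a}$ has index $N\mf a$. For any $\mf a$, the non-zero vectors of $\cM_{\mf a}$ have length $\gg(N\mf a)^{1/n}$, whence
\begin{equation}\label{sep}
|\{0\neq v\in\cM_{\mf a}:|v|\leq Z\}|\ll Z^m(N\mf a)^{-m/n}.
\end{equation}
Note that $2m>n$. If $N\mf a=p^j$ with $j\geq2$ and $p$ large, the index of $\cM_{\mf a}$ is a power of $p$ that exceeds $p$ by \eqref{sep}. Inclusion-exclusion now gives $\varrho(p)=|\{\mf p:N\mf p=p\}|+O(1/p)$, and \eqref{sing} converges by the prime ideal theorem.

Let $z=x^\kappa$ with a small fixed $\kappa>0$. Call $\mf n$ \emph{rough} if $N\mf n$ has no prime factor below $z$. Let $\cI$ be the set of rough ideals with squarefree norm. A rough ideal outside $\cI$ has a divisor of norm $p^j$ with $p\geq z$ and $2\leq j\leq n$. By \eqref{sep} we obtain
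\begin{equation}\label{sqfree}
\sum_{\mf n\text{ rough},\ \mf n\notin\cI}\bigl(\cA(\mf n)+\cB(\mf n)\bigr)\ll X^mz^{1-2m/n}.
\end{equation}
A rough ideal of norm $O(x)$ has $O_\kappa(1)$ divisors, so \eqref{sqfree} allows us to insert or remove squarefreeness conditions at will.

\begin{lemma}\label{typeI}
Fix $0<\gamma<m/n$. There is $c>0$ such that the following holds for each fixed $0<\kappa<c$ and large $X$. If $\mathcal S\in\{\cA,\cB\}$, $\mf a\in\cI$, $N\mf a\leq x^\gamma$ and $J$ is an interval, then
$$\sum_{\substack{\mf b\in\cI\\ N\mf b\in J}}\mathcal S(\mf a\mf b)=\bigl(1+O(e^{-c/\kappa})\bigr)\frac{\mf SX^m}{N\mf a}\prod_{p<z}\Bigl(1-\frac1p\Bigr)\int_{xt/N\mf a\in J}g(t)\,{\rm d}t+O(E(\mf a)).$$
The first implied constant is independent of $\kappa$. The error $E(\mf a)$ is independent of $J$, and $\sum_{\mf a}E(\mf a)\ll X^{m-\delta}$ for some $\delta=\delta(\gamma,\kappa)>0$.
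\end{lemma}

\textbf{Proof.} We use the lattice point argument of Daniel \cite{Da} in the form given to it in \cite{Ma} and \cite{Bl}. By \eqref{sqfree} we may sum over all rough $\mf b$. Write $x^\gamma=X^{m(1-3\delta_0)}$, and consider first $\mathcal S=\cA$.

Call $\mf a$ bad if the last successive minimum of $\cM_{\mf a}$ exceeds $X^{1-2\delta_0}$. Suppose that $\mf a$ is bad, $N\mf a\asymp M$, and the shortest vector has length $\asymp Y$. Then $Y^{m-1}X^{1-2\delta_0}\ll M$, so $Y\ll M^{1/m}X^{-\delta_0/m}$. By the divisor bound there are $O(Y^mX^\varepsilon)$ such ideals. Each lattice has $O(X^m/M+(X/Y)^{m-1})$ points of size $O(X)$. The bad ideals therefore contribute $O(X^{m-\delta_0+\varepsilon})$ in total to either side.

Let $\mf a$ not be bad, and let $q\leq X^{\delta_0/2}$ be a squarefree product of primes below $z$. Then $\cM_{\mf a}/q\cM_{\mf a}\cong\cM/q\cM$, and $q\cM_{\mf a}$ has a fundamental domain of diameter $O(qX^{1-2\delta_0})$. Hence
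$$\sum_{N\mf b\in J,\ q\mid N\mf b}\cA(\mf a\mf b)=\frac{X^m}{N\mf a}\Bigl(\frac{\varrho(q)}q\int_{xt/N\mf a\in J}g(t)\,{\rm d}t+O(qX^{-2\delta_0})\Bigr).$$
The fundamental lemma of the sieve \cite[Lemma 6.8]{FI2} with level $X^{\delta_0/2}$ has relative error $O(e^{-\delta_0/(2n\kappa)})$. Together with \eqref{sing} this gives the claim.

For $\mathcal S=\cB$ we apply the same sieve, using that there are $c_Ky+O(y^{1-1/n})$ ideals of norm at most $y$, and that $x/N\mf a\geq x^{1/3}$. The main term is the same, because
$c_K\prod_{p<z}\prod_{\mf p\mid p}(1-1/N\mf p)\sim\prod_{p<z}(1-1/p)$ by Mertens' theorem for $K$.

\section{Bilinear sums}\label{bilinear}

Fix fractional ideals $\Gamma_0,\Gamma$ of $K$ and $\eta>0$. Let
$$AB=X,\qquad X^{1/3+\eta}\ll B\ll X^{1/2-\eta},\qquad Q:=B^2/A,\qquad L:=X^{2/3}/B.$$
Then
\begin{equation}\label{sizes}
B^3=Q^2L^3,\quad QL^3=X,\quad A^3Q^3L^6=X^4,\quad X^{3\eta}\ll Q\ll BX^{-2\eta}.
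\end{equation}
Let $\alpha_a,\beta_b$ be bounded coefficients, supported on primitive $a\in\Gamma_0$ and primitive $b\in\Gamma$ with $|a|_\sigma\asymp A$ and $|b|_\sigma\asymp B$ for all $\sigma$.

Fix a non-zero alternating $F$-trilinear form $\det$ on $K$, and define a cross product by
$$\Tr_{K/F}((b_1\times b_2)b_3)=\det(b_1,b_2,b_3).$$
Let $\Gamma'$ be the $\cO$-module generated by the $b_1\times b_2$ with $b_1,b_2\in\Gamma$. Since $\Gamma'$ and $\Gamma_0$ are commensurable, each primitive $a\in\Gamma_0$ satisfies
\begin{equation}\label{defc}
Fa\cap\Gamma'=\mf c^{-1}a
\end{equation}
for one of finitely many fractional ideals $\mf c$ of $F$.

Choose $F$-linear forms $v\mapsto v_1,v_2$ on $K$ that are coordinates on the plane $\Tr_{K/F}v=0$. We scale them to be integral on all products $ab$ with $b\in\Gamma$ and $a$ in $\Gamma_0$ or in one of the modules $\mf c\Gamma'$. For $\xi\in F_\R^2$ put $\xi\cdot v=\xi_1v_1+\xi_2v_2$ and $e_\xi(v)=e(\Tr_{F/\Q}(\xi\cdot v))$. We study
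$$S(\xi):=\sum_{a\perp b}\alpha_a\beta_b\,e_\xi(ab).$$
The trivial bound is $X^{2d}\cL^{O(1)}$, by Lemma \ref{div}. We measure the distance of $\xi$ from the rationals by
$$h(\xi):=\max(h(\xi_1),h(\xi_2)),\qquad h(\xi_i):=\min_{0\neq t\in\cO}\max(|t|,X\|t\xi_i\|).$$

Let $\mf M_C$ be the set of $\omega\in K_\R$ within distance $\cL^C/B$ of $q^{-1}\cO_K$ for some positive integer $q\leq\cL^C$. We call $\beta$ \emph{balanced} if
$$\widehat\beta(\omega):=\sum_b\beta_b\,e(\Tr_{K/\Q}(\omega b))\ll_C B^n\cL^{-C}\qquad(\omega\in\mf M_C)$$
for every $C$. This property is preserved by twisting $\beta$ with a frequency from $\mf M_{C_1}$, for any fixed $C_1$.

\begin{prop}\label{main}
{\rm (a)} With $\Delta:=L^{-1}+h(\xi)^{-1}$ we have
$$S(\xi)\ll X^{2d}\cL^{O(1)}\bigl(Q^{-d/2}+\Delta^{d/4-\varepsilon}\bigr).$$
{\rm (b)} If $\beta$ is balanced and $h(\xi)\leq\cL^C$, then $S(\xi)\ll X^{2d}\cL^{-C}$, for every $C$.
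\end{prop}

The rest of this section prepares the proof of both parts. For a non-zero ideal $\mf q\subseteq\cO$ let $\PP(\mf q)$ be the projective plane of $\Gamma/\mf q\Gamma$, i.e.\ the set of free summands of rank one over $\cO/\mf q$. We have $|\PP(\mf q)|\ll(N_F\mf q)^2\log(2N_F\mf q)$. Let $\Gamma_P\subseteq\Gamma$ be the preimage of $P\in\PP(\mf q)$. The following statements are checked after localizing at a prime of $\cO$, where $\times$ becomes the usual cross product.
\begin{itemize}
\item[(i)] $\Gamma_P$ has index $(N_F\mf q)^2$, and $b_1\times b_2\in\mf q\Gamma'$ for $b_1,b_2\in\Gamma_P$.
\item[(ii)] A primitive vector lies in exactly one $\Gamma_P$. Two primitive vectors $b_1,b_2$ lie in the same one if and only if $b_1\times b_2\in\mf q\Gamma'$.
\item[(iii)] A vector $u\neq0$ lies in at most $|\PP(\mf q+\cont(u))|$ of the $\Gamma_P$.
\end{itemize}

Splitting $\alpha$ into $O(1)$ parts, we may assume that $\mf c$ in \eqref{defc} is constant on its support. For \emph{every} $0\neq a\in\mf c\Gamma'$ define
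$$G(a):=\sum_{\substack{b_1,b_2\perp a\\ b_1\times b_2\in\mf c^{-1}a}}\beta_{b_1}\overline{\beta_{b_2}}\,e_\xi(a(b_1-b_2)).$$
Write $Fa\cap\Gamma'=(\mf c\mf e)^{-1}a$ with $\mf e\subseteq\cO$. For $b_1,b_2\perp a$ we have $b_1\times b_2\in Fa$, so the second summation condition says $b_1\times b_2\in\mf e\Gamma'$. By (ii) this is an equivalence relation, hence $G(a)\geq0$. On the support of $\alpha$ the condition is void.

Choose a fixed smooth $\psi\geq0$ on $K_\R$, supported where all $|\cdot|_\sigma\asymp1$, with $\psi(a/A)\geq1$ on the support of $\alpha$. Cauchy's inequality gives $|S(\xi)|^2\ll A^{3d}\sum_a\psi(a/A)G(a)$. Write $b_1\times b_2=Da$, so that $D\in\mf c^{-1}$ and $|D|\ll Q$. If $D=0$, then $b_2/b_1$ is one of $O(1)$ units, and Lemma \ref{div} bounds the number of these terms by $X^{2d}\cL^{O(1)}$. If $D\neq0$, then $a$ is determined by $b_1,b_2,D$. It lies in $\mf c\Gamma'$ precisely if $b_1\times b_2\in\mf q\Gamma'$, where from now on $\mf q:=D\mf c$. We conclude that
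\begin{equation}\label{cauchy}
|S(\xi)|^2\ll X^{4d}\Bigl(\frac{\cL^{O(1)}}{Q^d}+\frac{|\Sigma|}{Q^{3d}L^{6d}}\Bigr),
\end{equation}
where
$$\Sigma:=\sum_{\substack{D\in\mf c^{-1}\\0<|D|\ll Q}}\sum_{P\in\PP(\mf q)}\sum_{b_1,b_2\in\Gamma_P}\beta_{b_1}\overline{\beta_{b_2}}\,\psi\Bigl(\frac{b_1\times b_2}{DA}\Bigr)e_\xi\Bigl(\frac{(b_1\times b_2)(b_1-b_2)}D\Bigr).$$

The weight $\psi$ forces $b_1,b_2$ to enclose at $\sigma$ an angle $O(\delta_\sigma)$, where $\delta_\sigma:=|D|_\sigma/Q\ll1$. Given $D$, choose at each infinite place a maximal $\delta_\sigma$-separated set of lines $\ell_\sigma$ in the three-dimensional space $K\otimes_FF_\sigma$. A \emph{cell} is a triple $\cC=(D,P,\ell)$ with $\ell=(\ell_\sigma)_\sigma$. Since $\prod_\sigma\delta_\sigma\asymp N_F\mf q/Q^d$, each $D$ belongs to $O(Q^{2d}\cL)$ cells. We give $\Gamma_P$ the norm
$$\|b\|_{\cC}:=B^{-1}\max_\sigma\max\bigl(|b|_\sigma,\ \delta_\sigma^{-1}{\rm dist}_\sigma(b,\ell_\sigma)\bigr),$$
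which satisfies
\begin{equation}\label{cellnorm}
|b|\leq B\|b\|_\cC,\qquad |(b\times b')/D|\ll A\|b\|_\cC\|b'\|_\cC.
\end{equation}
Sorting $b_1$ by the nearest $\ell$, we write $\Sigma=\sum_\cC\Sigma_\cC$. Here $\Sigma_\cC$ is the innermost sum of $\Sigma$ with $\beta_{b_1}\overline{\beta_{b_2}}$ replaced by a product $\beta'_{b_1}\beta''_{b_2}$ of bounded coefficients supported on $\|b_i\|_\cC\ll1$.

The unit ball of $\|\cdot\|_\cC$ has volume $\asymp B^{3d}\prod_\sigma\delta_\sigma^2\asymp L^{3d}(N_F\mf q)^2$, so $\lambda_1\lambda_2\lambda_3\asymp L^{-3}$ in Lemma \ref{lattice}. Since $\Gamma_P\supseteq D\mf c\Gamma$, we also have $\lambda_3\ll Q/B\ll1$. Hence, in every cell,
\begin{equation}\label{cellcount}
\lambda_1\ll1/L,\qquad|\{b\in\Gamma_P:\|b\|_\cC\ll1\}|\ll L^{3d}.
\end{equation}

\section{Minor arcs}

In this section we prove Proposition \ref{main}(a). In each cell choose a shortest non-zero vector $u\in\Gamma_P$. We replace $(b_1,b_2)$ in $\Sigma_\cC$ by $(b_1+y_1u,b_2+y_2u)$ and average over $y_1,y_2\in\cO$ with $|y_i|\leq L$. By \eqref{cellcount} the new variables still satisfy $\|b_i\|_\cC\ll1$. The cross product becomes
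$$b_1\times b_2+y_1\,(u\times b_2)+y_2\,(b_1\times u),$$
which has no term $y_1y_2$. Writing $\psi$ as a Fourier integral therefore separates $y_1$ from $y_2$ in the weight, at a cost $O(1)$. Next multiply this expression by $(b_1-b_2+(y_1-y_2)u)/D$. The argument of $e_\xi$ is a function of $y_1$, plus a function of $y_2$, plus $y_1y_2\,v(\cC,b_1+b_2)$, where
$$v(\cC,s):=\frac{s\times u}{D}\,u.$$

For bounded $c',c''$ and $\gamma\in F_\R$ we have
$$\sum_{|y_1|,|y_2|\leq L}c'_{y_1}c''_{y_2}\,e(\Tr_{F/\Q}(\gamma y_1y_2))\ll L^{2d}p(\gamma)^{1/2},$$
where
$$p(\gamma):=L^{-d}\,|\{y\in\cO:|y|\leq2L,\ \|y\gamma\|\leq1/L\}|.$$
To see this, apply Cauchy's inequality in $y_1$ with a majorant whose Fourier transform is supported in $|\cdot|\leq1/L$, and then Poisson summation. By \eqref{cellcount} we obtain
\begin{equation}\label{afterShift}
\Sigma\ll L^{3d}\sum_\cC\sum_{s\in\Gamma_P,\ \|s\|_\cC\ll1}p(\xi\cdot v(\cC,s))^{1/2}.
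\end{equation}

We now show that the vectors $v(\cC,s)$ are well spread. At the cost of a logarithm, restrict to cells with $\lambda/2<\|u\|_\cC\leq\lambda$, where $B^{-1}\ll\lambda\ll L^{-1}$. Then $|u|\leq B\lambda$. The vector $a=(s\times u)/D$ lies in $\mf c\Gamma'$ by (i). It satisfies $a\perp u$, and $|a|\ll A/L$ by \eqref{cellnorm}. In a given cell, $a$ determines $s$ modulo $Fu\cap\Gamma_P$, which leaves $O(\lambda^{-d})$ choices by Lemma \ref{lattice}. Put
$$W(u):=\sum_{\substack{a\in\mf c\Gamma',\ a\perp u\\|a|\ll A/L}}p(\xi\cdot au),$$
and let $\mathcal N(u)$ be the number of our cells whose chosen vector is $u$. We apply Cauchy's inequality first in $s$ and then in $u$. This bounds the contribution of these cells to the double sum in \eqref{afterShift} by
\begin{equation}\label{twoCauchy}
\ll\Bigl(L^{3d}\lambda^{-d}\sum_u\mathcal N(u)^2\sum_{0<|u|\leq B\lambda}W(u)\Bigr)^{1/2}.
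\end{equation}

\begin{lemma}\label{mult}
We have $\sum_u\mathcal N(u)^2\ll Q^{2d}(B\lambda)^{3d}\cL^{O(1)}$.
\end{lemma}

\textbf{Proof.} Given $u$ and $D$, there are $O(N_F(\mf q+\cont(u))^2\cL)$ choices for $P$, by (iii). The line $\ell_\sigma$ encloses with $u$ an angle $O(\delta_\sigma B\lambda/|u|_\sigma)$. The number of choices for $\ell$ is therefore
$$\ll\prod_\sigma\min\Bigl(\frac1{\delta_\sigma},\frac{B\lambda}{|u|_\sigma}\Bigr)^2\leq\prod_\sigma\frac{B\lambda}{\delta_\sigma|u|_\sigma}\ll\frac{(QB\lambda)^d}{N_F\mf q\,\prod_\sigma|u|_\sigma}.$$
Each $\mf q$ comes from $\cL^{O(1)}$ values of $D$, and
$$\sum_{N_F\mf q\ll Q^d}\frac{N_F(\mf q+\cont(u))^2}{N_F\mf q}\ll\cL\sum_{\mf g\mid\cont(u)}N_F\mf g\ll\cL^2N_F\cont(u).$$
Thus $\mathcal N(u)\ll(QB\lambda)^d\cL^{O(1)}/H(u)$, and Lemma \ref{height} gives the claim.

\begin{lemma}\label{bohr}
We have $\sum_{0<|u|\ll B/L}W(u)\ll(QL)^{2d}\Delta^{d-\varepsilon}\cL^{O(1)}$.
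\end{lemma}

\textbf{Proof.} The terms with $a=0$ contribute $\ll(B/L)^{3d}=Q^{2d}$, which is admissible. Otherwise $v=au$ is non-zero, has trace zero, and has coordinates $v_1,v_2\in\cO$ of size $O(Z)$, where $Z:=X/L^2=QL$. By Lemma \ref{div} it suffices to show
\begin{equation}\label{meanp}
Z^{-2d}\sum_{|v_1|,|v_2|\ll Z}p(\xi_1v_1+\xi_2v_2)\ll\Delta^{d-\varepsilon}\cL^{O(1)}.
\end{equation}
By symmetry assume $h:=h(\xi)=h(\xi_1)$. Insert the definition of $p$, fix $y$ and $v_2$, and subtract two admissible values of $v_1$. The left-hand side of \eqref{meanp} is then seen to be
$$\ll(ZL)^{-d}\,|\{y,y'\in\cO:|y|\leq2L,\ |y'|\ll Z,\ \|yy'\xi_1\|\leq2/L\}|.$$
The pairs with $yy'=0$ contribute $O(L^{-d})$. For the others put $t=yy'$, so that $0<|t|\ll ZL=X/L$.

The lattice $\cO\times\cO^\vee$ with the norm $(t,t^*)\mapsto\max(|t|,X|t\xi_1-t^*|)$ has $\lambda_1\lambda_2\asymp X$ and $\lambda_1=h$. Our $t$ give non-zero points of norm $O(X/L)$. If there are any, then $h\ll X/L$, and by Lemma \ref{lattice} their number is
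$$\ll\Bigl(\frac X{Lh}\Bigr)^d\Bigl(1+\frac hL\Bigr)^d=(ZL)^d\Delta^d.$$
A second application of Lemma \ref{div}, with $\Lambda=\cO$, accounts for the factorizations $t=yy'$ and proves \eqref{meanp}.\\

By \eqref{sizes} we have $L^{3d}\lambda^{-d}Q^{2d}(B\lambda)^{3d}\ll(QL)^{4d}$. The two lemmas thus bound \eqref{twoCauchy} by $(QL)^{3d}\Delta^{d/2-\varepsilon}\cL^{O(1)}$. It follows that
$$\Sigma\ll Q^{3d}L^{6d}\Delta^{d/2-\varepsilon}\cL^{O(1)},$$
and \eqref{cauchy} yields Proposition \ref{main}(a).

\section{Major arcs}

We turn to Proposition \ref{main}(b), and first reduce it to $\xi=0$. Write $e_\xi(v)=e(\Tr_{K/\Q}(\tilde\xi v))$ with $\tilde\xi\in K_\R$. A non-zero $t\in\cO$ with $|t|\leq T$ has $|t|_\sigma\geq T^{1-d}$ for all $\sigma$. Hence $h(\xi)\leq\cL^C$ implies that $\tilde\xi$ is within $\cL^{O(1)}/X$ of $q^{-1}\cO_K$ for some $q\leq\cL^{O(1)}$.

Split the $a$ into residue classes modulo a fixed multiple of $q$ and into boxes of side $A\cL^{-C_1}$. If $a_0$ lies in the same piece as $a$, then $e_\xi(ab)=e_\xi(a_0b)+O(\cL^{O(1)-C_1})$, where the exponent $O(1)$ does not depend on $C_1$. For large $C_1$ the error is admissible by Lemma \ref{div}. The sequence $\beta_be_\xi(a_0b)$ is again balanced. By \eqref{cauchy} it therefore suffices to prove, for $\xi=0$ and every $C$, that
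\begin{equation}\label{goal}
\Sigma\ll Q^{3d}L^{6d}\cL^{-C}=B^{6d}Q^{-d}\cL^{-C}.
\end{equation}

Let $Y=\cL^{C+1}$. By \eqref{box} there are $O(Q^d/Y)$ values of $D$ with $\min_\sigma\delta_\sigma<1/Y$. Each contributes $O(Q^{2d}L^{6d}\cL)$ by \eqref{cellcount}, so we may discard them. For the remaining $D$ we have $N_F\mf q\gg(Q/Y)^d$, and $\Gamma_P$ has $O(B^{3d}(N_F\mf q)^{-2})$ points of size $O(B)$.

As a function of $(b_1/B,b_2/B)$ on a fixed compact set, the weight $\psi$ has $j$-th derivatives $O(Y^j)$. We insert a smooth cutoff and separate $b_1$ and $b_2$ by Fourier inversion. The transform at frequency $\mathbf k$ is $O_j((1+|\mathbf k|/Y)^{-j})$ for all $j$, uniformly in $D$. The part $|\mathbf k|>Y\cL$ is negligible by a trivial estimate, and the other frequencies preserve the property of being balanced. By Cauchy's inequality it remains to show, for balanced $\beta$ and every $C_2$, that
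\begin{equation}\label{theta}
\Theta:=\sum_D\sum_{P\in\PP(\mf q)}\Bigl|\sum_{b\in\Gamma_P}\beta_b\Bigr|^2\ll B^{6d}Q^{-d}\cL^{-C_2}.
\end{equation}

The primitive vectors in $\Gamma_P$ occupy at most $N_F\mf q$ classes modulo $\mf q\Gamma$, and different $P$ give different classes. Let $\Gamma^\vee$ be the dual of $\Gamma$ under $\Tr_{K/\Q}$. Cauchy's inequality and Parseval's identity give
$$\sum_P\Bigl|\sum_{b\in\Gamma_P}\beta_b\Bigr|^2\leq(N_F\mf q)^{-2}\sum_{\omega\in\mf q^{-1}\Gamma^\vee/\Gamma^\vee}|\widehat\beta(\omega)|^2.$$
Let $\mf r(\omega)\subseteq\cO$ be the annihilator of $\omega\in K/\Gamma^\vee$. By \eqref{box}, $\omega$ occurs for $O(Q^d/N_F\mf r(\omega))$ values of $D$. Hence
\begin{equation}\label{theta2}
\Theta\ll Y^{2d}Q^{-d}\sum_{N_F\mf r(\omega)\ll Q^d}\frac{|\widehat\beta(\omega)|^2}{N_F\mf r(\omega)}.
\end{equation}
Since $\beta$ is balanced, the terms with $N_F\mf r(\omega)\leq\cL^{C_3}$ are negligible for any fixed $C_3$.

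Consider the terms with $N_F\mf r(\omega)\asymp U^d$, where $U\ll Q$. We claim that $O(1+(U^2/B)^d)$ of them lie within $1/B$ of any given $\omega_0$. Give $\cO\times\Gamma^\vee$ the norm $\max(|t|,B|t\omega_0-t^*|)$. By Minkowski's theorem $\mf r(\omega)$ contains some $t\neq0$ with $|t|\ll U$, and then $(t,t\omega)$ has norm $O(U)$. Distinct $\omega$ give non-proportional vectors. If there are $k\geq2$ of them, then $\lambda_2\ll U$, and by Lemma \ref{lattice} the ball of radius $B$ contains $\gg k(B/U)^{2d}$ points. But it contains only $O(B^d)$ points, as each $t$ admits $O(1)$ values of $t^*$. This proves the claim.

The large sieve inequality \cite{Hu} bounds the sum of $|\widehat\beta(\omega)|^2$ over a $1/B$-separated set by $O(B^{3d}\sum_b|\beta_b|^2)=O(B^{6d})$. The terms under consideration thus contribute $\ll B^{6d}(U^{-d}+(U/B)^d)$ to the sum in \eqref{theta2}. Summing dyadically and using $Q\ll BX^{-2\eta}$, we obtain \eqref{theta} for large $C_3$. This proves \eqref{goal} and completes the proof of Proposition \ref{main}.

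\section{Removing variables}

We now pass from the $F$-plane to its sublattice $\cM$ of corank $r\leq d/24$.

\begin{lemma}\label{measure}
Let $\mathcal G$ be a fixed closed subgroup of $(F_\R/\cO^\vee)^2$ of dimension $r$. For $T\geq1$, the set of $\xi\in\mathcal G$ with $h(\xi)\leq T$ has Haar measure $O(X^{-r}T^{3r+\varepsilon})$.
\end{lemma}

\textbf{Proof.} This is a repulsion argument in the spirit of \cite{RM}. We may assume $T^2\leq cX$ with a small constant $c$, since otherwise the bound is trivial. The group $\mathcal G$ lifts to a bounded part of finitely many translates of $U\otimes\R$, where $U\subseteq F^2$ is a $\Q$-subspace of dimension $r$. Cut it into $O(T^{2r})$ pieces of diameter at most $cT^{-2}$.

If $h(\xi)\leq T$, there are $t_i\in\cO$ and $t_i^*\in\cO^\vee$ with $0<|t_i|\leq T$ and $|t_i\xi_i-t_i^*|\leq T/X$. Suppose that $s_i,s_i^*$ belong in the same way to another point of the same piece. Then $s_it_i^*-t_is_i^*\in\cO^\vee$ has size at most $3c$, so it vanishes. Thus $\zeta_i=t_i^*/t_i$ depends only on the piece, and $|t_i(\xi_i-\zeta_i)|\leq T/X$.

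The numbers $|t_i|_\sigma\in[T^{1-d},T]$ fall into $O(T^\varepsilon)$ systems of dyadic ranges. Within one system we may use a single pair $(t_1,t_2)$, if we replace $T/X$ by $2T/X$. The map $(\xi_1,\xi_2)\mapsto(t_1\xi_1,t_2\xi_2)$ embeds the lattice $U\cap\cO^2$ into $\cO^2$. It therefore multiplies $r$-dimensional volumes on $U\otimes\R$ by a factor $\gg1$. Each piece and system contributes $O((T/X)^r)$, and the lemma follows.

\begin{prop}\label{typeII}
Fix $\theta>(d+2r)/n$ and $\eta>0$. Let $\alpha,\beta$ be bounded functions supported on $\cI$, with $\beta$ supported on $x^\theta\leq N\mf b\leq x^{1/2-\eta}$. Suppose that for every $C$
\begin{equation}\label{SW}
\sum_{N\mf b\leq y}\beta(\mf b)\chi(\mf b)\ll_C y\cL^{-C},
\end{equation}
uniformly in $y$ and in Hecke characters $\chi$ of size at most $\cL^C$. Then $\cA[\alpha*\beta]$ and $\cB[\alpha*\beta]$ are $O(X^m\cL^{-C})$ for every $C$.
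\end{prop}

\textbf{Proof.} For $\cB$ this follows from \eqref{SW} with $\chi=1$ by partial summation. For $\cA$ we may assume $\theta\geq(d+2r)/n+\eta$. Choose $\mu_0\in K^\times$ such that $\mu_0\cM$ lies in the plane of trace zero.

Restrict $\mf a$ to an ideal class and to a dyadic range $N\mf a\asymp A^n$, and put $B=X/A$, so that $X^\theta\ll B\ll X^{1/2-\eta}$. Write $\mf a=a\Gamma_0^{-1}$ with $\Gamma_0$ fixed, choosing for each $\mf a$ one $a$ all of whose conjugates have size $\asymp A$. Put $\Gamma=\mu_0\mf m\Gamma_0^{-1}$. Then $(v)=\mf a\mf b\mf m$ is equivalent to $\mu_0v=ab$ with $b\in\Gamma$ and $\mf b=b\Gamma^{-1}$. Our sum becomes
$$\sum_{ab\in\mu_0\cM}\alpha_a\beta_b\,w\Bigl(\frac{ab}{\mu_0X}\Bigr),\qquad\alpha_a=\alpha(\mf a),\quad\beta_b=\beta(b\Gamma^{-1})\phi(b/B),$$
for a suitable fixed smooth $\phi$ with compact support in $K_\R^\times$. All $a$ and $b$ that occur are primitive.

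We check that $\beta_b$ is balanced. For $\omega\in\mf M_C$ write $\phi(b/B)e(\Tr_{K/\Q}(\omega b))=\phi_1(b)\phi_2(b/B)$, where $\phi_1$ is periodic modulo $q\Gamma$ with $q\ll\cL^C$, and $\phi_2$ has $j$-th derivatives $O(\cL^{Cj})$. Our ideals $\mf b$ are coprime to $q$. Expand $\phi_1$ into characters of $(\cO_K/q)^\times$ and $\phi_2$ into characters of $K_\R^\times$. Poisson summation over the associates of $b$ retains the characters trivial on units, and these extend to Hecke characters. The class of $\mf b$ is detected by class group characters. In this way $\widehat\beta(\omega)$ becomes a superposition, of total mass $\cL^{O(1)}$, of sums $\sum_{N\mf b\asymp B^n}\beta(\mf b)\chi(\mf b)$. The characters of size exceeding $\cL^{nC+2}$ have mass smaller than any power of $\cL^{-1}$, and \eqref{SW} applies to the others.

Extend $w$ smoothly to $K_\R$ and remove it by Fourier inversion in $(a/A,b/B)$. Frequencies exceeding $\cL$ are negligible by Lemma \ref{div}, and the others keep $\beta_b$ balanced. Let $\mathcal G$ be the annihilator of $\mu_0\cM\subseteq\cO^2$ in $(F_\R/\cO^\vee)^2$. It has dimension $r$, and by orthogonality
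$$\sum_{ab\in\mu_0\cM}\alpha_a\beta_b=\int_{\mathcal G}S(\xi)\,{\rm d}\xi.$$
Let $T_0=\cL^{C_1}$. The part $h(\xi)\leq T_0$ is $O(X^{2d-r}\cL^{-C})$ by Proposition \ref{main}(b) and Lemma \ref{measure}. For the rest we use Proposition \ref{main}(a). If $\varepsilon$ is small, then
$$Q^{d/2}\gg X^{(3\theta-1)d/2}\geq X^{r+\eta},\qquad L^{d/4-\varepsilon}\gg X^{(1/6+\eta)(d/4-\varepsilon)}\geq X^{r+\eta/5}.$$
The second inequality is the source of the condition $r\leq d/24$. Since $3r\leq d/8$, Lemma \ref{measure} also gives
$$\int_{h(\xi)>T_0}h(\xi)^{-d/4+\varepsilon}\,{\rm d}\xi\ll X^{-r}T_0^{-d/9}.$$
Choosing $C_1$ large completes the proof.

\section{Decomposition of the primes}

Fix $\theta$ and $\gamma$ with
$$\frac{d+2r}{n}<\theta<\frac38,\qquad 1-\theta<\gamma<\frac mn.$$
This is possible since $(d+2r)/n\leq13/36$. We then choose $\kappa$ small, $\eta$ small in terms of $\kappa$, and $X$ large. In this section we display the dependence on $\kappa$ and $\eta$, except in terms that are $o(X^m/\cL)$. Let $\mathcal P$ be the set of prime ideals in $\cI$. We compare $\one_{\mathcal P}$ with the function
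$$\Psi(\mf n):=\one_{\cI}(\mf n)\sum_{\mf d\mid\mf n,\ N\mf d\leq x^{1/2}}\mu(\mf d).$$
Truncated M\"obius sums are used in a similar way by Ford and Maynard \cite{FM}. The sum of $1/N\mf d$ over $\mf d\in\cI$ with $N\mf d\leq x$ is $O(1/\kappa)$. Hence Lemma \ref{typeI} and \eqref{sqfree} give
\begin{equation}\label{Psi}
\cA[\Psi]-\cB[\Psi]\ll\kappa^{-2}e^{-c/\kappa}\frac{X^m}{\cL},\qquad\cB[|\Psi|]\ll\kappa^{-2}\frac{X^m}{\cL}.
\end{equation}

Cut $[\kappa,\infty)$ into consecutive intervals of length $\eta$. The \emph{pattern} of $\mf n\in\cI$ is the multiset of the intervals containing $\log N\mf p/\log x$, as $\mf p$ runs over the prime factors of $\mf n$. Ideals of norm $O(x)$ have boundedly many patterns, each with $O(1/\kappa)$ members. A pattern is \emph{critical} if the sum of some of its intervals comes within $\eta$ of $\theta$ or $1/2$. It is \emph{bilinear} if it is not critical and some such sum lies in $[\theta,1/2]$. All other patterns are \emph{residual}.\\

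\emph{Critical patterns.} An ideal with a critical pattern has a divisor $\mf d\in\cI$ for which $\log N\mf d/\log x$ is within $O(\eta/\kappa)$ of $\theta$ or $1/2$. The sum of $1/N\mf d$ over such $\mf d$ is $O_\kappa(\eta)$, as one sees by fixing all prime factors but one. By Lemma \ref{typeI}, these ideals contribute $O_\kappa(\eta X^m/\cL)$ to $\cA[|\Psi|]+\cB[|\Psi|]$.\\

\emph{Bilinear patterns.} The function $\Psi$ is constant on such a pattern. Split the pattern into two parts, the second of which has sum in $[\theta,1/2-\eta]$. Let $\alpha,\beta_0$ be the indicator functions of the ideals in $\cI$ with these two patterns. On $\cI$, the convolution $\alpha*\beta_0$ is a positive integer multiple of the indicator function of the whole pattern.

Let $\Delta_0=\exp(-\cL^{1/3})$. Cut $[x^\theta,x^{1/2-\eta}]$ into $O(\cL/\Delta_0)$ intervals $J$ whose endpoints have ratio at most $1+\Delta_0$. On each set $\{\mf b\in\cI:N\mf b\in J\}$ let $\beta_1$ be the mean value of $\beta_0$ on this set, and put $\beta_1=0$ elsewhere. Then $0\leq\beta_1\leq1$.

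We claim that $\beta=\beta_0-\beta_1$ satisfies \eqref{SW}. For $\chi(\mf b)=(N\mf b)^{it}$ the sum is $O((1+|t|)\Delta_0y)$ by construction. For any other $\chi$, consider the sum of $\chi(\mf b)$ over $\mf b\in\cI$ with $N\mf b\leq y$, with or without a prescribed pattern. Fix all prime factors of $\mf b$ except the largest. That one has degree one, and its norm runs over an interval above $z$. Lemma \ref{hecke} thus bounds the sum by $O(y\exp(-c'\sqrt{\cL}))$ with $c'>0$. This absorbs the number of intervals $J$, and the claim follows.

Proposition \ref{typeII} now applies to $\alpha*\beta$, and Lemma \ref{typeI} applies to $\alpha*\beta_1$ on each $J$. Since $\alpha,\beta_1\geq0$, we obtain
$$\cA[\alpha*\beta_0]=\bigl(1+O(e^{-c/\kappa})\bigr)\cB[\alpha*\beta_0]+o(X^m/\cL).$$
By \eqref{sqfree} and the second bound in \eqref{Psi}, all bilinear patterns together contribute $O(\kappa^{-2}e^{-c/\kappa}X^m/\cL)$ to $\cA[\Psi]-\cB[\Psi]$.\\

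\emph{Residual patterns.} Let $\mf n\in\cI$ have norm $\asymp x$ and a residual pattern; this includes all $\mf n\in\mathcal P$ of such norm. Passing to complementary divisors, we see that no divisor of $\mf n$ has norm in $[x^\theta,x^{1-\theta}]$.

Suppose that $\mf n$ has a prime factor $\mf p$ with $N\mf p\leq x^{1-2\theta}$. For $\mf d\mid\mf n\mf p^{-1}$, the conditions $N\mf d\leq x^{1/2}$ and $N(\mf d\mf p)\leq x^{1/2}$ are then equivalent, so $\Psi(\mf n)=0$. Otherwise $\mf n$ has at most three prime factors, because $1-2\theta>1/4$. With one factor $\Psi(\mf n)=1$, and with two $\Psi(\mf n)=0$. With three, each has norm $O(x^{4\theta-1})$, hence less than $x^\theta$, and $\Psi(\mf n)=1-3=-2$. On these ideals we therefore have
$$\Psi=\one_{\mathcal P}-2\cdot\one_{\mathcal E},$$
where $\mathcal E$ is a set of products of three prime ideals with norms in $[x^{1-2\theta},x^\theta]$.\\

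Combining the three cases with \eqref{Psi}, we arrive at
\begin{equation}\label{final}
\cA[\one_{\mathcal P}]=\cB[\one_{\mathcal P}]+2\cA[\one_{\mathcal E}]-2\cB[\one_{\mathcal E}]+\bigl(O(\kappa^{-2}e^{-c/\kappa})+O_\kappa(\eta)\bigr)\frac{X^m}{\cL}.
\end{equation}
The left-hand side counts the prime values of $|f|$ with weight $w(\mathbf x/X)$. By the prime ideal theorem,
$$\cB[\one_{\mathcal P}]\sim\frac{\mf SX^m}{\log x}\int w,\qquad
\cB[\one_{\mathcal E}]\leq\Bigl(\frac16\iint_{\substack{u_1+u_2+u_3=1\\u_1,u_2,u_3\leq\theta}}\frac{{\rm d}u_1\,{\rm d}u_2}{u_1u_2u_3}+o(1)\Bigr)\cB[\one_{\mathcal P}].$$
The domain of integration is a triangle of area $(3\theta-1)^2/2$, on which $u_1u_2u_3\geq\theta^2(1-2\theta)$. We drop $\cA[\one_{\mathcal E}]\geq0$ from \eqref{final} and let $X\to\infty$, $\eta\to0$, $\kappa\to0$, in this order. This gives
$$\liminf_{X\to\infty}\frac{\cA[\one_{\mathcal P}]}{\cB[\one_{\mathcal P}]}\geq1-\frac{(3\theta-1)^2}{6\theta^2(1-2\theta)}.$$
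Now let $\theta$ decrease to $(d+2r)/n\in[1/3,13/36]$. At the limit, $3\theta-1=2r/d$ and $\theta^2(1-2\theta)>0.036$, so the right-hand side is at least $1-19r^2/d^2$.

If $r=0$, we also apply Lemma \ref{typeI} with $\gamma=1/2$ and one fixed admissible $\kappa<1/4$, taking for $\mf a$ the prime ideals in $\cI$ with norm in $[x^{1-2\theta},x^\theta]$. For large $X$ this shows $\cA[\one_{\mathcal E}]\ll(\theta-1/3)X^m/\cL$, with a constant independent of $\theta$. As $\theta\to1/3$, \eqref{final} yields $\cA[\one_{\mathcal P}]\sim\cB[\one_{\mathcal P}]$. Theorem \ref{thm1} follows on approximating the indicator function of $\mathcal R$ from below and above by weights $w$.

\end{document}
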